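\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Kh}{K_h^{(1)}}
\newcommand{\dbar}{\overline d}
\DeclareMathOperator{\val}{val}
\let\leq\leqslant
\let\geq\geqslant
\let\epsilon\varepsilon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Separators and Padded Decompositions]{General Separators and Optimal Padded Decompositions in Induced-Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Davies, Rzążewski, Spalding-Jamieson, and Walczak proved that an $m$-edge graph excluding the $1$-subdivision of $K_h$ as an induced minor has a balanced separator of size $\Oh(h\log h\cdot\sqrt m)$.
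They round a fractional solution of value $\Oh(h\sqrt m)$, by a method that is tied to a single balance constraint.

We extend their theorem to arbitrary vertex costs, arbitrarily small pieces, and any number of simultaneous balance constraints.
In each case, a separator within a factor $\Oh(\log h)$ of the fractional optimum exists and can be found in deterministic polynomial time.
This factor is best possible.
In particular, the flow-cut gap for vertex multicut in these graphs is $\Theta(\log h)$.

We also prove the conjecture of the same authors that every vertex-weighted shortest-path metric of such a graph has an $(\Oh(\log h),\Omega(1))$-padded decomposition scheme.
Both results come from one structural statement: these graphs contain an induced subgraph that carries an $h^{-\Oh(1)}$ fraction of any given weight and whose components have weak diameter bounded by an absolute constant.
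\end{abstract}

\maketitle

\section{Introduction}

The planar separator theorem of Lipton and Tarjan~\cite{LT} says that deleting $\Oh(\sqrt n)$ vertices from an $n$-vertex planar graph can leave components with at most $2n/3$ vertices each.
A set with this effect is a \emph{balanced separator}.
In classes that contain dense graphs, the natural parameter is the number $m$ of edges.
Fox and Pach~\cite{FP} conjectured that string graphs have balanced separators of size $\Oh(\sqrt m)$, and Matoušek~\cite{Mat} came within a logarithmic factor.
Lee~\cite{Lee} gave an argument for all region intersection graphs over a proper minor-closed class, which Korhonen and Lokshtanov~\cite{KL} carried over to graphs with an excluded induced minor.
Both arguments used a padded decomposition whose construction later turned out to be incorrect.

Davies, Rzążewski, Spalding-Jamieson, and Walczak~\cite{DRSW} proved these separator theorems by another route.
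Recall that an \emph{induced minor} is obtained by deleting vertices and contracting edges.
We write $\Kh$ for the $1$-subdivision of $K_h$.
Throughout, $h\geq2$, $\log$ is to base $2$, and all implicit constants are absolute.

\begin{theorem}[{\cite[Theorem~1.8]{DRSW}}]\label{thm:old}
Every $m$-edge graph with no $\Kh$ induced minor has a balanced separator of size $\Oh(h\log h\cdot\sqrt m)$, which can be found in deterministic polynomial time.
\end{theorem}

The bound is the product of a fractional bound $\Oh(h\sqrt m)$ and a rounding loss $\Oh(\log h)$.
The rounding uses an embedding into the line that preserves the \emph{average} distance.
This suits one balance constraint with a constant ratio.
It gives no control over a prescribed list of pairs, and the obvious recursion down to small pieces loses a further logarithmic factor.
In this paper, we show that none of these restrictions is needed.

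A \emph{measure} on a graph $G=(V,E)$ is a function $\mu\colon V\to\RR_{\geq0}$, extended to sets by summation.
Let $\calM$ be a finite family of measures.
A set $S\subseteq V$ is a \emph{$t$-separator} for $\calM$ if $\mu(C)\leq t$ for every component $C$ of $G-S$ and every $\mu\in\calM$.

We use the spreading-metric relaxation of this notion, as in~\cite{ENRS}.
For vertex weights $w\colon V\to\RR_{\geq0}$, let $\ell_w(u,v)$ be the least total weight of the vertices of a $u$--$v$ path.
Thus $\ell_w(v,v)=w(v)$, and $\ell_w(u,v)=\infty$ if there is no such path.
Call $w$ a \emph{fractional separator} for $\calM$ if
\[
\sum_{u\in V}\mu(u)\max\{0,\,1-\ell_w(u,v)\}\leq1
\qquad\text{for all $v\in V$ and $\mu\in\calM$.}
\]
Given costs $c\colon V\to\RR_{\geq0}$, let $\tau^*$ be the minimum of $\sum_vc(v)w(v)$ over all fractional separators.
The indicator function of a $1$-separator is a fractional separator, so every $1$-separator costs at least $\tau^*$.

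\begin{theorem}\label{thm:main}
Let $G$ be a graph with no $\Kh$ induced minor.
For all vertex costs, every finite family $\calM$ of measures, and every $\epsilon\in(0,1]$, there is a $(1+\epsilon)$-separator for $\calM$ of cost
\[\Oh\bigl(\epsilon^{-1}\log h\bigr)\cdot\tau^*.\]
For rational input, it can be found in deterministic polynomial time, without knowing $h$.

Moreover, if $G$ has $n$ vertices and $m\geq1$ edges, all costs are $1$, and $\calM$ consists of the single measure $\mu\equiv2/n$, then $\tau^*\leq448h\sqrt m$.
\end{theorem}

Theorem~\ref{thm:old} is the case described in the last sentence, with $\epsilon=1/3$; in that case we recover its bound and do not lower it.
What is new is that the loss $\Oh(\log h)$ is independent of the size of the pieces and of the number of constraints.
Two other cases are the following.

\begin{corollary}\label{cor:main}
Let $G$ be a graph with vertex costs and no $\Kh$ induced minor.
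Each of the following can be found in deterministic polynomial time.
\begin{enumerate}
\item For $k\geq1$ and $\epsilon\in(0,1]$, a set whose deletion leaves components with at most $(1+\epsilon)k$ vertices, of cost $\Oh(\epsilon^{-1}\log h)$ times that of the cheapest set leaving components with at most $k$ vertices.
\item For any list of pairs of distinct vertices, a set meeting all paths that join a listed pair, of cost $\Oh(\log h)$ times the maximum total flow between the pairs, where the costs serve as vertex capacities.
\end{enumerate}
\end{corollary}

The factor $\log h$ in Theorem~\ref{thm:main} is optimal.
A cubic expander with $N$ vertices, where $h/2\leq N<h$, has no $\Kh$ induced minor.
A constant weight $\Oh(1/\log N)$ is a fractional separator for $\mu\equiv2/N$, while every balanced separator has $\Omega(N)$ vertices.
Listing all pairs at distance at least $\frac12\log N$ gives the same lower bound for Corollary~\ref{cor:main}(2).

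\subsection*{Padded Decompositions and Clustered Sets}

We follow the terminology of~\cite{CF,DRSW}.
For vertex weights $w$, the \emph{endpoint-light} metric $d_w^G$ is the shortest-path metric in which an edge $uv$ has length $\frac12(w(u)+w(v))$.
The \emph{endpoint-heavy} metric $\dbar_w^G$ equals $\ell_w$ on pairs of distinct vertices.
We allow zero and infinite distances, and we note that $d_w^G\leq\dbar_w^G\leq2d_w^G$.
A metric $d$ has a \emph{$(\beta,\delta)$-padded decomposition scheme} if for every $\Delta>0$ there is a random partition into sets of diameter at most $\Delta$ such that, for every point $x$ and every $\gamma\in[0,\delta]$, the closed ball $B_d(x,\gamma\Delta)$ lies in one part with probability at least $e^{-\beta\gamma}$.

Region intersection graphs over $K_h$-minor-free graphs have no $\Kh$ induced minor.
For this subclass, Lee~\cite{Lee} claimed the parameters $(\Oh(h^2),\Omega(1))$, and Davies et al.~\cite[Theorem~1.4]{DRSW} proved $(\Oh(h^2),\Omega(1/h))$.
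Our second result confirms their conjecture~\cite[Conjecture~1.7]{DRSW} on the whole class.

\begin{theorem}\label{thm:pad}
Let $G$ be a graph with no $\Kh$ induced minor.
For all vertex weights $w$, the metrics $d_w^G$ and $\dbar_w^G$ have $\bigl(\Oh(\log h),\Omega(1)\bigr)$-padded decomposition schemes.
\end{theorem}

Both theorems follow from a statement about unweighted distances.
Call $Y\subseteq V(G)$ \emph{clustered} if every component of $G[Y]$ lies in a ball of radius $67$ in $G$.

\begin{theorem}\label{thm:cluster}
Let $G=(V,E)$ be a graph with no $\Kh$ induced minor.
For every measure $\mu$, there is a clustered set $Y$ with $\mu(Y)=\Omega(h^{-7})\cdot\mu(V)$.
\end{theorem}

The proof is self-improving.
Suppose that the best possible fraction is $1/\kappa$.
This yields low-diameter decompositions with loss $\Oh(\log\kappa)$ (Section~\ref{sec:round}).
Using them repeatedly, we keep half of the measure and obtain a coarse form of bounded treedepth (Section~\ref{sec:struct}).
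The depth is doubly exponential in $h$, but the balls involved have radius $3$.
We then show that depth $M$ can be reduced to $\Oh(h^2\log^3M)$, losing a factor $\Oh(\log\log M)$ in measure and a constant factor in radius (Section~\ref{sec:reduce}).
Two such reductions give $\kappa=\Oh((h+\log\kappa)^7)$, and hence $\kappa=\Oh(h^7)$.

\subsection*{Other Related Works}

For edge-weighted $K_h$-minor-free graphs, low-diameter decompositions go back to Klein, Plotkin, and Rao~\cite{KPR}, and the optimal padding $\Oh(\log h)$ is due to Conroy and Filtser~\cite{CF}.
Walczak~\cite{Wal}, building on Hickingbotham, Illingworth, Micek, and Walczak~\cite{HIMW}, recently presented a proof that graphs excluding a fat minor have bounded Assouad--Nagata dimension.
Combined with the arguments of~\cite[Section~6]{DRSW}, this gives versions of our theorems for each fixed $h$.
There, both the number of colors and the radius depend on $h$, through Ramsey-type arguments.
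We do not use that result.

On the side of balanced separators, Lin~\cite{Lin} and Conroy, Le, and Spalding-Jamieson~\cite{CLS} obtained the optimal size $\Oh(h\sqrt n)$ for $K_h$-minor-free graphs.
For induced-minor-free graphs, Le and Spalding-Jamieson~\cite{LS} gave linear-time algorithms, and Filtser, Karol, Le, and Lehner~\cite{FKLL} found balanced separators made of few stars.

\section{From Clustered Sets to Separators and Padded Decompositions}\label{sec:round}

Two vertex sets \emph{touch} if they intersect or are joined by an edge.
A set is \emph{connected} if it is non-empty and induces a connected subgraph.
The \emph{touching graph} of an indexed family of sets has an edge for each pair that touches.
We begin with a variant of a standard observation on region intersection graphs~\cite{Lee}.

\begin{lemma}\label{lem:touch}
If $G$ has no $\Kh$ induced minor, then neither does the touching graph of any family of connected sets in $G$.
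\end{lemma}

\begin{proof}
Take an induced minor model of $\Kh$ in the touching graph, and replace each branch set by the union of its members.
This gives connected sets $A_i$ and $A_{ij}$ in $G$ whose touching graph is $\Kh$.
Replace each $A_{ij}$ by the interior of a shortest $A_i$--$A_j$ path in $G[A_i\cup A_{ij}\cup A_j]$.
This interior is non-empty and lies in $A_{ij}\setminus(A_i\cup A_j)$, so we obtain an induced minor model in $G$.
\end{proof}

Let $\calG_{h,n}$ be the class of graphs with at most $n$ vertices and no $\Kh$ induced minor.
Let $\kappa=\kappa(h,n)\geq1$ be the least number such that, for every $G\in\calG_{h,n}$ and every measure $\mu$, some clustered set has measure at least $\mu(V(G))/\kappa$.
A single vertex is clustered, so $\kappa\leq n$.
Put
\[\beta:=\bigl\lceil806\,(8+4\ln\kappa)\bigr\rceil.\]

For the rest of this section, fix $G=(V,E)\in\calG_{h,n}$ and vertex weights $w$, and write $d:=d_w^G$.
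An \emph{$r$-family} is a family of vertex sets that have $d$-diameter at most $402r$ and are pairwise at $d$-distance greater than $r$.
The next lemma removes the weights in the same way as~\cite[Proposition~6.4]{DRSW}.

\begin{lemma}\label{lem:family}
For every $r>0$ and every measure $\mu$, the union of some $r$-family has measure at least $\mu(V)/\kappa$.
\end{lemma}

\begin{proof}
Call $v$ heavy if $w(v)>2r$, and light otherwise.
A heavy vertex is at distance greater than $r$ from every other vertex.
For a light vertex $x$, the ball $B_d(x,r/2)$ is connected and consists of light vertices.
Let $G'$ be the touching graph of these balls, indexed by the light vertices.
By Lemma~\ref{lem:touch}, $G'\in\calG_{h,n}$.

If $xy\in E(G')$, then $d(x,y)\leq r/2+2r+r/2=3r$.
Conversely, let $x\neq y$ be light with $d(x,y)\leq r$.
Every vertex of a shortest $x$--$y$ path lies in one of the two balls, so $xy\in E(G')$.
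Take a clustered set of $G'$ with at least a $1/\kappa$ fraction of the measure of the light vertices.
Its components in $G'$ have $d$-diameter at most $134\cdot3r=402r$.
Together with the heavy singletons, they form the required family.
\end{proof}

The following is region growing in the style of Garg, Vazirani, and Yannakakis~\cite{GVY}, started from a set instead of a vertex.

\begin{proposition}\label{prop:cut}
For all costs $c$ and every $\Delta>0$, there is $X\subseteq V$ with
\[c(X)\leq\frac{\beta}{\Delta}\sum_{v\in V}c(v)w(v)\]
such that $\ell_w(u,v)\leq\Delta$ whenever $u$ and $v$, possibly equal, lie in the same component of $G-X$.
Such a set can be found in deterministic polynomial time, without knowing $\kappa$.
\end{proposition}

\begin{proof}
Let $r:=\Delta/806$ and $\mu(v):=c(v)w(v)$.
First put into $X$ all vertices with $w(v)>r/8$, at cost at most $8\mu(V)/r$.
Let $U$ be the set of the other vertices.
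We repeat the following step while $\mu(U)>0$.

Apply Lemma~\ref{lem:family} to the restriction of $\mu$ to $U$.
The $r/2$-neighborhoods of the members of an $r$-family are disjoint.
By averaging, there is a set $A\subseteq U$, contained in a $d$-ball of radius $402r$, such that
\begin{equation}\label{eq:seed}
\mu(A)>0\qquad\text{and}\qquad\mu\bigl(U\cap B_d(A,r/2)\bigr)\leq\kappa\,\mu(A).
\end{equation}
For $v\in U$, let $I_v$ be the closed interval of length $w(v)$ centered at $d(v,A)$.
Adjacent vertices have intersecting intervals.
Define
\[
X_\theta:=\{v\in U:\theta\in I_v\},\qquad
A_\theta:=\{v\in U:\min I_v\leq\theta\},\qquad
F(\theta):=\int_{-\infty}^\theta c(X_s)\,ds.
\]
Then $F(\theta)\leq\mu(A_\theta)$, $F(r/8)\geq\mu(A)$, and $A_{3r/8}\subseteq B_d(A,r/2)$.
Therefore
\[\int_{r/8}^{3r/8}\frac{c(X_\theta)}{F(\theta)}\,d\theta=\ln\frac{F(3r/8)}{F(r/8)}\leq\ln\kappa,\]
so some $\theta\in[r/8,3r/8]$ satisfies $c(X_\theta)\leq(4\ln\kappa)\,\mu(A_\theta)/r$.
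Add $X_\theta$ to $X$, and remove $A_\theta$ from $U$.
There is no edge between $A_\theta\setminus X_\theta$ and the new set $U$.
For $u,v\in A_\theta$, we have $\ell_w(u,v)\leq d(u,v)+r/8\leq806r$.

Once $\mu(U)=0$, put the vertices of $U$ of cost zero into $X$; the others have weight zero.
The sets $A_\theta$ from different steps are disjoint, so $c(X)\leq(8+4\ln\kappa)\mu(V)/r$, as required.

For the algorithm, choose $\theta$ to minimize $c(X_\theta)/\mu(A_\theta)$, which takes $\Oh(|V|)$ values.
To find $A$, consider for each $x\in V$ the linear program with variables $y_a\geq0$ for $a\in U\cap B_d(x,402r)$ and $z_v\geq0$ for $v\in U$:
\[
\text{minimize }\sum_v\mu(v)z_v\quad\text{subject to}\quad\sum_a\mu(a)y_a=1,\quad z_v\geq y_a\text{ whenever }d(a,v)\leq r/2.
\]
For some $x$, the optimum is at most $\kappa$.
Integrating over $t\geq0$ shows that one of the sets $\{a:y_a>t\}$ then satisfies~\eqref{eq:seed}.
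We take the level set with the best ratio over all $x$.
\end{proof}

For padded decompositions, we use truncated exponential radii, as in~\cite{Bar}.
The analogous implication for sparse covers is proved in~\cite{CF}.

\begin{proposition}\label{prop:pad}
The metric $d$ has a $\bigl(6448\ln(\kappa+1),\frac1{1612}\bigr)$-padded decomposition scheme.
\end{proposition}

\begin{proof}
Given $\Delta>0$, put
\[r:=\frac{\Delta}{403},\qquad\lambda:=\frac{4\ln(\kappa+1)}{r},\qquad\phi(s):=\max\bigl\{0,\,e^{-\lambda s}-e^{-\lambda r/2}\bigr\}\quad(s\in\RR).\]
By Lemma~\ref{lem:family} and the minimax theorem, there is a random $r$-family that covers each vertex with probability at least $1/\kappa$.
We perform independent rounds.
In each round, draw such a family and, independently, a uniform $\theta\in(0,1)$.
For each member $A$, let $A^+:=\{v:\phi(d(v,A))>\theta\}$.
These sets are disjoint and have diameter at most $403r=\Delta$.
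The vertices of $A^+$ that are still unassigned form a new part.
Almost surely, all vertices are eventually assigned.

Fix $x\in V$ and $t\in[0,r/4]$.
Let $f$ be the distance from $x$ to the union of the random family, and let $F(s):=\mathbb E\,\phi(f+s)$.
In one round, some $A^+$ meets $B_d(x,t)$ with probability at most $F(-t)$, and some $A^+$ contains $B_d(x,t)$ with probability at least $F(t)$.
Considering the first round in which the ball is met, we see that it lies in one part with probability at least $F(t)/F(-t)$.

Since $f=0$ with probability at least $1/\kappa$, for $|s|\leq r/4$ we have
\[F(s)\geq\phi(r/4)/\kappa=(\kappa+1)^{-2}=e^{-\lambda r/2}.\]
Also $-\phi'\leq\lambda(\phi+e^{-\lambda r/2})$ wherever the derivative exists.
Hence $-F'\leq2\lambda F$ at all but finitely many points of $[-r/4,r/4]$, and $F(t)/F(-t)\geq e^{-4\lambda t}$.
Substituting $t=\gamma\Delta$ gives the result.
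\end{proof}

\section{Main Structural Result}\label{sec:struct}

A \emph{$(\rho,M)$-ranking} of a set $Y\subseteq V(G)$ is a map $g\colon Y\to\{1,\dots,M\}$ such that, in every connected subset of $Y$, the vertices of least rank lie in a ball of radius $\rho$ in $G$.
For $\rho=0$, such a ranking exists if and only if $G[Y]$ has treedepth at most $M$.

\begin{theorem}\label{thm:rank}
Let $G=(V,E)\in\calG_{h,n}$, and let $\beta$ be as in Section~\ref{sec:round}.
For every measure $\mu$, some set $Y$ with $\mu(Y)\geq\mu(V)/2$ has a $(3,M)$-ranking, where $M=(2\beta h^2)^{2^{h+2}}$.
\end{theorem}

The proof alternates between localizing and deleting, as in Dvořák's Baker game~\cite{DvoB}.
We delete balls rather than vertices, as in the flatness theorem of~\cite{FLMPP}.
The strategy keeps trying to build a model of $\Kh$, and each failure moves one branch set closer to all remaining vertices.

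\begin{proof}
\textbf{The process.}
We run a branching process, starting once in each component of $G$.
Each branch has a current connected set $D$, its \emph{arena}, and makes moves of two kinds.
\begin{itemize}
\item To \emph{mark} a vertex $z\in V$, remove from $D$ all vertices at distance at most $3$ from $z$ in $G$.
\item To \emph{cut at scale $r$}, remove a set $X\subseteq D$ with $\mu(X)\leq\beta\mu(D)/r$ such that any two vertices in one component of $G[D]-X$ are joined by a path in $G[D]$ with at most $r$ vertices.
This is possible by Proposition~\ref{prop:cut}, applied to $G[D]$ with $w\equiv1$ and $c=\mu$.
\end{itemize}
After each move, the process continues separately in every component of what is left.
A branch ends when nothing is left.

We give a strategy under which every branch ends after finitely many moves, makes at most $M$ marks, and has $\sum\beta/r\leq1/2$, summed over its cuts.
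This suffices.
Indeed, let $Y$ be the set of vertices removed by marks.
Charging each cut to its arena shows that $\mu(V\setminus Y)\leq\mu(V)/2$.
Give a vertex rank $k$ if it is removed by the $k$th mark of its branch.
A connected subset of $Y$ with least rank $k$ stays in one arena until the $k$th mark, so its vertices of rank $k$ lie in a ball of radius $3$.

\smallskip
\textbf{The frame.}
Let $r_1:=2\beta h^2$ and $r_{i+1}:=r_i^2$.
A branch maintains connected sets $Z_1,\dots,Z_j$ of marked vertices and integers $s_1,\dots,s_j$, where $0\leq j\leq h$; initially $j=0$.
These determine sets $V=W_1\supseteq\dots\supseteq W_{j+1}$ as follows.
An \emph{$i$-walk} is a walk whose internal vertices lie in $W_i$; its ends are unrestricted.
For $v\in V$, let $d_i(v)$ be the least length of an $i$-walk from $v$ to $Z_i$, and put
\[W_{i+1}:=\{v\in W_i:d_i(v)\geq4\}.\]
Thus $d_i$ and $W_{i+1}$ depend only on $Z_1,\dots,Z_i$.
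Note that
\begin{equation}\label{eq:lip}
d_i(v)\leq d_i(u)+1\qquad\text{whenever $u\in W_i\cup Z_i$ and $uv\in E$.}
\end{equation}
The arena is at distance at least $4$ in $G$ from all marked vertices, so it lies in $W_{j+1}$.
We keep two invariants.
\begin{itemize}
\item[(F1)] $d_k(z)\geq3$ whenever $k<i\leq j$ and $z\in Z_i$.
\item[(F2)] $d_i(y)\leq s_i$ for every $i\leq j$ and every $y$ in the arena.
\end{itemize}

If $j<h$, we \emph{open level} $i:=j+1$.
Cut at scale $r_i$, choose a vertex $z$ of the new arena, set $Z_i:=\{z\}$, $s_i:=r_i$, and $j:=i$, and mark $z$.
Both invariants hold, because the arena before the cut was contained in $W_i$.

\smallskip
\textbf{Attempts.}
If $j=h$, we make an \emph{attempt}.
It starts with $B_i:=Z_i$ for each $i$, and it treats the pairs $\{a,b\}\subseteq\{1,\dots,h\}$ one at a time, trying to add a \emph{connector} $E_{ab}$ for each.
Let $P$ be the union of the sets $B_i$ and the connectors built so far.
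All these sets are connected, all their vertices are marked, and the following hold.
\begin{itemize}
\item[(A1)] $Z_i\subseteq B_i\subseteq Z_i\cup\{v\in W_i:d_i(v)\leq2\}$.
\item[(A2)] Every vertex $v$ of a connector has $d_k(v)\geq3$ for all $k$.
\item[(A3)] No two sets $B_i$ touch, no two connectors touch, and $E_{ab}$ touches $B_k$ exactly when $k\in\{a,b\}$.
\end{itemize}
At the start, (A3) follows from (F1).
By (A1) and~\eqref{eq:lip}, every vertex touching $B_k$ has $d_k\leq3$.
Hence
\begin{equation}\label{eq:far}
B_k\text{ does not touch }W_i\qquad\text{for }k<i.
\end{equation}

To treat the pair $\{a,b\}$, cut at scale $r_{h+1}$.
Let $D^-$ and $D$ be the arenas before and after this cut.
Call $y\in D$ \emph{$i$-free} if every $i$-walk from $y$ to $P$ has length at least $s_i$.
There are two cases.

\smallskip
\emph{Success: for both $i\in\{a,b\}$, there is an $i$-free vertex $y_i$.}
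Fix $i\in\{a,b\}$ and write $s:=s_i$.
By (F2) and freeness, $d_i(y_i)=s$, and in particular $s\geq4$.
Choose an $i$-walk $p_0\dots p_s$ from $y_i$ to $Z_i$.
The vertices $p_0,\dots,p_{s-1}$ lie in $W_i$, so freeness gives that, for $t<s$,
\begin{equation}\label{eq:free}
\text{every $i$-walk from $p_t$ to $P$ has length at least $s-t$.}
\end{equation}
Add $p_{s-2}$ and $p_{s-1}$ to $B_i$.
Let $E_{ab}$ consist of the vertices $p_0,\dots,p_{s-3}$ of both walks, together with a $y_a$--$y_b$ path in $G[D^-]$ with at most $r_{h+1}$ vertices.
Mark all the new vertices.
In the following verification, $P$ still denotes the old union.

Property (A1) is immediate, so~\eqref{eq:far} holds for the enlarged sets.
For (A2), the vertices of $D^-$ have $d_k\geq4$ for all $k$.
Consider $p_t$ with $t\leq s-3$.
If $k<i$, then $d_k(p_t)\geq4$, since $p_t\in W_i$.
If $k\geq i$, then every $k$-walk is an $i$-walk, so $d_k(p_t)\geq3$ by~\eqref{eq:free}.

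For (A3), the set $D^-$ does not touch $P$, and by~\eqref{eq:free} neither do $p_0,\dots,p_{s-2}$.
Every vertex touching $p_{s-1}$ has $d_i\leq2$, by~\eqref{eq:lip}.
So $p_{s-1}$ touches no connector, by (A2), and no $Z_k$ with $k>i$, by (F1).
It follows that all connectors satisfy (A3), and that $B_k$ does not touch $Z_{k'}$ for $k<k'$.
Since $B_{k'}\subseteq Z_{k'}\cup W_{k'}$, \eqref{eq:far} shows that $B_k$ does not touch $B_{k'}$.

We then move to the next pair.
By (A3) and Lemma~\ref{lem:touch}, not all pairs can succeed.

\smallskip
\emph{Failure: for some $i\in\{a,b\}$, there is no $i$-free vertex.}
Every $y\in D$ has an $i$-walk $Q_y$ to $P$ of length at most $s_i-1$.
This length is positive, and all vertices of $Q_y$ except possibly the last lie in $W_i$.
By~\eqref{eq:far}, $Q_y$ ends in one of $B_i,\dots,B_h$ or in a connector.
For each such set $F$ in which some $Q_y$ ends, choose one such $y$.
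Add to $Z_i$ the set $F$, the walk $Q_y$, and an $i$-walk of length at most $s_i$ from $y$ to the old $Z_i$.
The new set $Z_i$ is connected.
Decrease $s_i$ by one, set $j:=i$, mark the unmarked vertices of $Z_i$, and end the attempt.

The set $W_i$ and the functions $d_k$ for $k<i$ have not changed.
All walks $Q_y$ now end in $Z_i$, so (F2) holds.
Every vertex of the new $Z_i$ lies in $W_i$, in a connector, or in one of the old sets $Z_i,\dots,Z_h$.
In each case it has $d_k\geq3$ for all $k<i$, so (F1) holds too.

\smallskip
\textbf{Counting.}
Fix a branch.
While its arena is non-empty, (F2) gives $s_i\geq1$.
Between two openings of level $i$, level $i+1$ is opened at most once for each value of $s_i$, hence at most $r_i$ times; the same holds after the last opening of level $i$.
For $i=h$, this applies with attempts in place of openings of level $i+1$.
Thus level $i$ is opened at most $r_1\cdots r_{i-1}=r_i/r_1$ times, and there are at most $r_{h+1}/r_1$ attempts.
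In particular, the branch ends.
Each opening makes one cut and each attempt at most $\binom h2$, so
\[\sum_{\text{cuts}}\frac\beta r\leq\left(h+\binom h2\right)\frac{\beta}{r_1}\leq\frac12.\]

Write $R:=r_{h+1}$.
A success marks at most $3R$ vertices and a failure at most $2h^2R$, so an attempt marks at most $4h^2R$.
The openings mark at most $hR/r_1\leq R$ vertices in total.
The number of marks is therefore at most $R+4h^2R^2/r_1\leq R^4=M$.
\end{proof}

\section{Reducing the Number of Ranks}\label{sec:reduce}

We need two lemmas.
The first turns a ranking into pieces that are covered by few balls.
It applies a dyadic coloring twice, in the spirit of the color reduction of Cole and Vishkin~\cite{CV}.

\begin{lemma}\label{lem:dyadic}
Let $Y\subseteq V(G)$ have a $(\rho,M)$-ranking, where $M\geq4$.
Then $Y$ can be colored with $\Oh(\log\log M)$ colors so that every monochromatic component is covered by at most $M$ balls of radius $\rho+3$ in $G$.
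\end{lemma}

\begin{proof}
In this proof, intervals are non-empty finite intervals of positive integers.
Let $\val(I)$ be the largest $b$ such that the interval $I$ contains a multiple of $2^b$.
This multiple is unique, and we call it the \emph{pivot} of $I$.
Two intersecting intervals with equal values have the same pivot, since their union is an interval with that value.

Let $g$ be the ranking, and let $a_s(v)$ be the least rank in the ball of radius $s$ around $v$ in $G[Y]$.
Define
\[I(v):=[a_2(v),a_1(v)],\qquad J(v):=[a_3(v),g(v)],\qquad T(v):=[\val(I(v))+1,\ \val(J(v))+1].\]
If $u,v\in Y$ are equal or adjacent, then $a_{s+1}(u)\leq a_s(v)$ and $a_{s+1}(v)\leq a_s(u)$ for all $s$.
Hence $I(u)$ meets $I(v)$, $I(u)\subseteq J(v)$, and $I(v)\subseteq J(u)$.
Consequently, $T(u)$ meets $T(v)$.

Color $v$ by $\val(T(v))$.
Since $T(v)\subseteq[1,\log M+1]$, this uses $\Oh(\log\log M)$ colors.
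In a monochromatic component, all intervals $T(v)$ have the same pivot, say $b+1$.
So no $I(v)$ contains a multiple of $2^{b+1}$, and every $J(v)$ contains a multiple of $2^b$.
The union of the intervals $I(v)$ over the component is an interval, so it lies strictly between consecutive multiples $x$ and $x+2^{b+1}$ of $2^{b+1}$.
As $J(v)\supseteq I(v)$, each $J(v)$ contains one of $x$, $x+2^b$, and $x+2^{b+1}$.
Split each color into three accordingly.

A monochromatic component $C$ of the refined coloring has a number $\theta\leq M$ with $a_3(v)\leq\theta\leq g(v)$ for all $v\in C$.
For $1\leq t\leq\theta$, let $D_t$ be the component of $G[\{v\in Y:g(v)\geq t\}]$ that contains $C$.
The vertices of rank $t$ in $D_t$ lie in one ball of radius $\rho$.
Given $v\in C$, put $t:=a_3(v)$.
A path of length at most $3$ in $G[Y]$ joins $v$ to a vertex of rank $t$, and it has no vertex of smaller rank, so it lies in $D_t$.
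Enlarging the radii of these at most $M$ balls by $3$ therefore covers $C$.
\end{proof}

The second lemma ranks a graph with few vertices.
Its proof is the separator argument of Plotkin, Rao, and Smith~\cite{PRS}, which was adapted to induced minors by Filtser, Karol, Le, and Lehner~\cite{FKLL}.
Dvořák~\cite{DvoS} used a similar recursion for sparse graphs.
We need a weighted form, so we give the details.

\begin{lemma}\label{lem:small}
Let $N\geq2$ and $G=(V,E)\in\calG_{h,N}$.
For every measure $\mu$, some set $Y$ with $\mu(Y)\geq\mu(V)/2$ has a $\bigl(1,\Oh(h^2\log^3N)\bigr)$-ranking.
\end{lemma}

\begin{proof}
We may assume $\mu(V)=N$.
Put $\nu:=\mu+1$, so that $\nu\geq1$ and $\nu(V)\leq2N$.
Let $q:=\lfloor\log N\rfloor+1$ and $\eta:=1/(4q)$, and choose an integer $L=\Oh(\log^2N)$ with $(1+\eta)^L\geq2N$.
Put $b:=4h^2(L+1)$.
We write $N[P]$ for the closed neighborhood of a set $P$.

We claim that every connected set $U$ has subsets $X$ and $P$ such that $\nu(X)\leq\eta\nu(U)$, $|P|\leq b$, and each component of $G[U]-X-N[P]$ has at most $|U|/2$ vertices.

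Work in $G[U]$.
Maintain a set $X$ and an induced minor model of an induced subgraph of $\Kh$, both initially empty.
The branch set of a vertex of degree $k$ in $\Kh$ will have at most $(2L+2)k$ vertices.
The degrees sum to $2h(h-1)$, so the union $P$ of the branch sets has size at most $b$.

Suppose that $G[U]-X-N[P]$ has a component $D$ with more than $|U|/2$ vertices.
Discard branch sets one at a time, as long as this leaves $D$ a component.
Afterwards, every remaining branch set $B$ touches a vertex $u_B\notin D$ that has a neighbor in $D$ and touches no other branch set.
Since $D$ does not touch $P$, we have $u_B\notin P$.
\begin{enumerate}
\item Suppose that $G[D]$ has diameter at most $2L$.
Some vertex $x$ of $\Kh$ has no branch set.
Choose $v\in D$.
For each branch set $B$ of a neighbor of $x$, join $v$ to $u_B$ by a path with at most $2L+2$ vertices, all of which except $u_B$ lie in $D$.
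The union of $\{v\}$ and these paths is disjoint from $P$ and touches exactly the required branch sets.
Make it the branch set of $x$.
\item Otherwise, $G[D]$ has two disjoint balls of radius $L$, one of which has at most $|U|/2$ vertices.
Let $A_t$ be the ball of radius $t$ in $G[D]$ with the same center.
By the choice of $L$, some $t\in\{0,\dots,L-1\}$ has $\nu(A_{t+1})\leq(1+\eta)\nu(A_t)$.
Add $A_{t+1}\setminus A_t$ to $X$, and charge its measure to $A_t$.
\end{enumerate}
In both cases, the next component with more than $|U|/2$ vertices, if there is one, is a proper subset of $D$.
In case (2), it avoids $A_t$.
So the procedure terminates and charges each vertex at most once, which proves the claim.

Apply the claim to every component of $G$, and recurse into the components that remain.
There are at most $q$ levels of recursion, so the sets $X$ have total $\nu$-measure at most $q\eta\nu(V)\leq N/2$.
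Let $Y$ be the complement of their union; then $\mu(Y)\geq N/2$.
For a set $U$ at level $i\in\{0,\dots,q-1\}$, enumerate $P$ as $p_1,p_2,\dots$.
Give each $v\in Y\cap U\cap N[P]$ the rank $ib+k$, where $k$ is least with $v\in N[p_k]$.
A connected subset of $Y$ with least rank $ib+k$, where $1\leq k\leq b$, lies in one set $U$ of level $i$.
Its vertices of least rank therefore lie in $N[p_k]$, and we have a $(1,qb)$-ranking.
\end{proof}

\begin{proposition}\label{prop:reduce}
Let $G$ have no $\Kh$ induced minor, and let $Y\subseteq V(G)$ have a $(\rho,M)$-ranking, where $M\geq4$.
For every measure $\mu$, some $Y'\subseteq Y$ with $\mu(Y')\geq\mu(Y)/\Oh(\log\log M)$ has a $\bigl(3\rho+10,\Oh(h^2\log^3M)\bigr)$-ranking.
\end{proposition}

\begin{proof}
Take a color class of largest measure in Lemma~\ref{lem:dyadic}.
Its components do not touch, so it suffices to rank at least half of the measure of each component $C$.

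Cover $C$ by at most $M$ balls of radius $\rho':=\rho+3$ with distinct centers.
Assign every vertex in the union of these balls to its nearest center, breaking ties by a fixed order of the centers.
The resulting cells are connected, and each lies within distance $\rho'$ of its center.
Their touching graph $Q$ belongs to $\calG_{h,M}$.

Give each cell the measure of its intersection with $C$, and apply Lemma~\ref{lem:small} to $Q$.
Keep the vertices of $C$ whose cells are ranked, and give each the rank of its cell.
The cells meeting a connected set of kept vertices form a connected set in $Q$.
Those of least rank all touch one cell, so they lie within distance $3\rho'+1=3\rho+10$ of its center.
\end{proof}

\section{Proofs of Main Results}

We first close the recursion for $\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Fix $h$ and $n$, let $\kappa=\kappa(h,n)$, and put $L:=h+\log\kappa$.
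Let $G=(V,E)\in\calG_{h,n}$, and let $\mu$ be a measure.
By Theorem~\ref{thm:rank}, a set of measure at least $\mu(V)/2$ has a $(3,M_0)$-ranking, where
\[\log\log M_0=h+2+\log\log(2\beta h^2)=\Oh(L).\]
Proposition~\ref{prop:reduce} gives a set of measure at least $\mu(V)/\Oh(L)$ with a $(19,M_1)$-ranking, where $4\leq M_1=\Oh(h^2\log^3M_0)$.
Thus $\log M_1=\Oh(L)$.
A second application gives a set of measure at least $\mu(V)/\Oh(L^2)$ with a $(67,M_2)$-ranking, where $M_2=\Oh(h^2L^3)=\Oh(L^5)$.

In this last ranking, the vertices of any one rank form a clustered set.
One of these sets has measure at least $\mu(V)/\Oh(L^7)$.
Since $G$ and $\mu$ were arbitrary, the definition of $\kappa$ yields
\[\kappa\leq C\,(h+\log\kappa)^7\]
for an absolute constant $C$.
If $\log\kappa\leq h$, then $\kappa\leq2^7Ch^7$.
Otherwise $\kappa\leq2^7C\log^7\kappa$, which bounds the finite number $\kappa$ by an absolute constant.
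Hence $\kappa(h,n)=\Oh(h^7)$, uniformly in $n$.
\end{proof}

In particular, $\beta=\Oh(\log h)$.

\begin{proof}[Proof of Theorem~\ref{thm:pad}]
For $d_w^G$, apply Proposition~\ref{prop:pad} with $\kappa=\Oh(h^7)$.
For $\dbar_w^G$ and diameter $\Delta$, use the decomposition of $d_w^G$ with diameter $\Delta/2$.
Since $d_w^G\leq\dbar_w^G\leq2d_w^G$, each parameter changes by a factor of at most $2$.
\end{proof}

For the last sentence of Theorem~\ref{thm:main}, we use the flow bound of Korhonen and Lokshtanov, with the constant from~\cite[Proposition~2.3 and Section~5]{DRSW}.

\begin{proposition}[{\cite[Lemma~4.4]{KL}}]\label{prop:kl}
Let $F$ be a connected graph with at least two vertices, at most $m$ edges, and no $\Kh$ induced minor.
Then there are vertex weights $w$ of total at most $56h\sqrt m$ such that $\sum_{u\neq v}\ell_w(u,v)\geq|V(F)|^2$, where the sum is over ordered pairs.
\end{proposition}

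\begin{proof}[Proof of Theorem~\ref{thm:main}]
An optimal fractional separator $w$ is given by a linear program of polynomial size.
It has non-negative variables $w(v)$, $x_{uv}$, and $y_{uv}$, and constraints
\[
x_{vv}\leq w(v),\qquad x_{u'v}\leq x_{uv}+w(u')\ \ (uu'\in E),\qquad y_{uv}\geq1-x_{uv},\qquad\sum_u\mu(u)y_{uv}\leq1\ \ (\mu\in\calM).
\]
Apply Proposition~\ref{prop:cut} to $w$ with $\Delta:=\epsilon/(1+\epsilon)$.
The resulting set $S$ costs at most $\beta\tau^*/\Delta=\Oh(\epsilon^{-1}\log h)\,\tau^*$.
If $C$ is a component of $G-S$, then the constraint at any $v\in C$ gives $(1-\Delta)\mu(C)\leq1$ for all $\mu\in\calM$.
Thus $\mu(C)\leq1+\epsilon$.

It remains to bound $\tau^*$ for unit costs and $\mu\equiv2/n$.
This is a standard peeling argument.
Put $T:=56h\sqrt m$ and $X:=\emptyset$.
We may assume that $G$ has a component $U$ with more than $n/2$ vertices, as otherwise $\tau^*=0$.
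Apply Proposition~\ref{prop:kl} to $G[U]$ to get weights $w$, and compute $\ell_w$ in $G[U]$.
If every $x\in U$ has at most $n/2$ vertices $u$ with $\ell_w(x,u)\leq1/4$, then $\mathbf 1_X+4w$ is a fractional separator, and we stop.

Otherwise, choose a vertex $x$ violating this condition, and put $f:=\ell_w(x,\cdot)$.
Since $\ell_w(u,v)\leq f(u)+f(v)$, we have $\sum_uf(u)\geq|U|/2$.
For $\theta\geq1/4$, define
\[A_\theta:=\{u\in U:f(u)>\theta\},\qquad X_\theta:=\{u\in A_\theta:f(u)-w(u)\leq\theta\}.\]
Then $\int_{1/4}^\infty|A_\theta|\,d\theta\geq|U|/4>n/8$ and $\int_{1/4}^\infty|X_\theta|\,d\theta\leq T$.
So some $\theta$ has $A_\theta\neq\emptyset$ and $|X_\theta|\leq8T|A_\theta|/n$.
Add $X_\theta$ to $X$.
Now $U\setminus A_\theta$ is a component of $G-X$ with more than $n/2$ vertices, and we repeat with it in place of $U$.

The sets $A_\theta$ used are disjoint and have fewer than $n/2$ vertices in total.
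Hence $|X|\leq4T$ when we stop, and $\tau^*\leq8T=448h\sqrt m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), apply Theorem~\ref{thm:main} to the measure $\mu\equiv1/k$.

For (2), let $\calM$ consist of the indicator functions of the listed pairs, and take $\epsilon=1/2$.
A $\frac32$-separator for $\calM$ meets all paths that join a listed pair.
By linear programming duality, the maximum total flow equals the minimum of $\sum_vc(v)w(v)$ subject to $\ell_w(s,t)\geq1$ for all listed pairs $\{s,t\}$.
Such a weighting satisfies $\ell_w(s,v)+\ell_w(t,v)\geq1$ for every $v$, so it is a fractional separator for $\calM$.
Thus $\tau^*$ is at most the maximum total flow.
\end{proof}

\section{Conclusion: Impact on Previous Works}

\subsection*{Region Intersection Graphs}
Theorem~\ref{thm:pad} establishes the claim of Lee denoted by $(\star)$ in~\cite{DRSW}, with $\Oh(\log h)$ in place of $\Oh(h^2)$.
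The applications that need this claim in full generality, which~\cite{DRSW} recovered only with a weaker dependence on $h$, can use it again as originally stated.

\subsection*{Low-Diameter Decompositions}
The last section of~\cite{DRSW} asks for a Klein--Plotkin--Rao decomposition of induced-minor-free graphs.
Proposition~\ref{prop:cut} with $w\equiv1$ gives one in deterministic polynomial time: deleting an $\epsilon$ fraction of the total vertex cost leaves components of weak diameter $\Oh(\epsilon^{-1}\log h)$.

\subsection*{Minors and Fat Minors}
An edge-weighted $K_h$-minor-free graph becomes an instance of Theorem~\ref{thm:pad} if we subdivide each edge, put its length on the new vertex, and give the original vertices weight zero.
This yields a different proof of the padded decomposition theorem of Conroy and Filtser~\cite{CF}.
Our proof relies on closure under induced subgraphs, so it does not apply to the fat-minor-free graphs of~\cite{Wal}.
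Whether those admit logarithmic padding at large scales is left open.

\end{document}
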